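\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,float}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\floatstyle{boxed}\newfloat{Algorithm}{ht}{alg}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caI}{\mathcal{I}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\ACIT}{\textsc{ACIT}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Img}{Im}
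\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\poly}{poly}

\title{Shrunk subspaces: plain Sinkhorn iteration and arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A shrunk subspace certifies the noncommutative rank of a matrix space. Franks, Soma, and Goemans found the smallest one, for $p$ matrices of size $n\times n$, by a modified Sinkhorn iteration with $\tilde O(n^{13}(n+p))$ arithmetic operations. We improve this result in two directions. First, the unmodified operator Sinkhorn iteration already finds the subspace, after $\tilde O(n^3)$ iterations and $\tilde O(pn^6)$ operations. Second, we solve the weighted problem, which is to maximize a linear function of the dimension vector over the subrepresentations of a quiver representation. Earlier algorithms take time polynomial in the magnitude of the weights. Ours is deterministic, works over every field, and uses polynomially many arithmetic operations regardless of the weights.

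As an application, exact membership, separation, and linear optimization for Brascamp-Lieb polytopes of all ranks are in randomized polynomial time. We also show that membership is polynomial-time equivalent to arithmetic circuit identity testing, already in rank three.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $\caA\subseteq\C^{m\times n}$ be spanned by $A_1,\dots,A_p$. The noncommutative rank of $\caA$ equals $n-c$, where $c$ is the maximum of
\[
\delta(U):=\dim U-\dim\caA U
\]
over all subspaces $U\subseteq\C^n$. The maximizers are closed under sum and intersection. The least of them, $R^*$, is the \emph{smallest shrunk subspace}. It plays the role of the smallest Hall blocker of a bipartite graph.

The number $c$ can be computed in deterministic polynomial time by operator scaling \cite{Gur04,GGOW20}, by algebraic methods \cite{IQS18}, or by optimization on CAT(0) spaces \cite{HH21}. Franks, Soma, and Goemans \cite{FSG} showed that scaling can also produce $R^*$. They introduced a new scaling problem with majorization constraints, ran a Sinkhorn-style algorithm on a perturbed objective, and rounded the result. For Gaussian integer entries of absolute value at most $M$, their main theorem gives
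\begin{equation}\label{eq:fsg}
O\big(n^7(m+n)^3(m+n+p)\,((m+n)\log(m+n)+n^3\log(Mnp))\big)
\end{equation}
arithmetic operations on numbers of polynomial bit length.

Applications usually need a weighted version. A \emph{quiver representation} consists of vector spaces $V_i$ and linear maps between them, called arrows. A \emph{subrepresentation} is a choice of subspaces $U_i\subseteq V_i$ that is respected by all arrows. Given weights $\theta_i\in\R$, the \emph{weighted shrunk subspace problem} asks for the smallest subrepresentation that maximizes
\[
\theta(U):=\sum_i\theta_i\dim U_i .
\]
Two spaces with weights $(1,-1)$ give back $R^*$. Deciding whether $\theta(V)=0$ and the maximum is $0$ is King's criterion for semistability \cite{King94}. Integer weights can be removed by taking $|\theta_i|$ copies of $V_i$, but this costs exponential time when the weights are written in binary.

\subsection{Our contribution}
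Write $\Phi(X)=\sum_iA_iXA_i^\dagger$, $\Phi^*(Y)=\sum_iA_i^\dagger YA_i$, and $\Lambda=\log(2mnpM)$. Gurvits's operator Sinkhorn iteration is
\begin{equation}\label{eq:sinkhorn}
X_0=I_n,\qquad Y_t=\Phi(X_t)^{-1},\qquad X_{t+1}=\Phi^*(Y_t)^{-1}.
\end{equation}
It is defined when $\Phi(I_n)$ and $\Phi^*(I_m)$ are invertible, which one can arrange by deleting dependent rows and columns. Our first result is that the orthogonal projection $\pi_{R^*}$ can be read off its iterates.

\begin{theorem}\label{thm:sinkhorn}
Let the $A_i$ have Gaussian integer entries of absolute value at most $M$. The iterates \eqref{eq:sinkhorn} satisfy
\[
\big\|X_t\,(X_t+2^{\lfloor t/2n\rfloor}I_n)^{-1}-\pi_{R^*}\big\|\le e^{O(n^2\Lambda)-t/(22n)}.
\]
Algorithm~\ref{alg:plain} finds $R^*$ exactly after $O(n^3\Lambda)$ iterations. It makes
\[
O\big(n^3(m+n)(pmn+(m+n)^2)\Lambda\big)
\]
arithmetic operations on numbers of polynomial bit length.
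\end{theorem}

This improves \eqref{eq:fsg} for all $m,n,p$. For $m=n$, the bound drops from $O(n^{13}(n+p)\Lambda)$ to $O(pn^6\Lambda)$. On the way we show that the denominators of $\pi_{R^*}$ have $O(n^2\Lambda)$ bits, where \cite{FSG} had $O(n^5\log(Mn))$. We do not know whether the iteration count is optimal.

Our second result removes all dependence on the weights. Throughout, field operations include tests for zero.

\begin{theorem}\label{thm:weighted}
Let $\F$ be any field. Given a quiver representation over $\F$ with total dimension $n$ and $p$ arrows, and given real weights, Algorithm~\ref{alg:weighted} deterministically solves the weighted shrunk subspace problem. It makes $\poly(n,p)$ field operations and $\poly(n)$ additions, subtractions, and comparisons of weights. For a finite field and rational weights, it runs in polynomial time in the Turing model.
\end{theorem}

The quiver may have cycles and loops. This algorithm is algebraic rather than a scaling algorithm, and its exponent is large. Over $\Q$ it gives no polynomial bound on bit lengths. Theorem~\ref{thm:hard} shows that no algorithm can, because the answer itself may have exponentially many bits.

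\subsection{Applications: Brascamp-Lieb polytopes of all ranks}
For full row-rank matrices $B_j\in\C^{n_j\times n}$, $j=1,\dots,p$, the Brascamp-Lieb polytope $BL(B)$ consists of the $x\in\R^p_{\ge0}$ with
\begin{equation}\label{eq:bl}
\sum_jn_jx_j=n,\qquad \sum_jx_j\dim B_jW\ge\dim W\quad\text{for all subspaces }W\subseteq\C^n.
\end{equation}
It describes the exponents for which the Brascamp-Lieb inequality holds with a finite constant \cite{BCCT08}. It has \emph{rank $r$} if all $n_j=r$. It is a face of the packing polytope $P(B)$, which consists of the $x\geq0$ with $\sum_jx_j\dim(U\cap\row B_j)\le\dim U$ for all subspaces $U$.

Membership can be tested in time polynomial in the common denominator of $x$ \cite{GGOW18}. In rank two it is in $\textsc{NP}\cap\textsc{coNP}$ \cite{FSG}, and in fact in \textsc{P} \cite{HIOS25}. For general rank, Hirai \cite{Hir26} recently gave an additive FPTAS for the packing problem, and he records as open whether membership is \textsc{NP}-hard or solvable in polynomial time.

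We determine the complexity of this problem. Let $\ACIT$ be the problem of deciding whether a division-free arithmetic circuit over $\Z$ computes the zero polynomial. It lies in \textsc{coRP} \cite{IM83}.

\begin{theorem}\label{thm:bl}
For Gaussian rational matrices and rational vectors written in binary, the following problems are solvable in deterministic polynomial time with an $\ACIT$ oracle, and hence in randomized polynomial time:
\begin{enumerate}
\item computing the dimension vector of the smallest weighted shrunk subspace;
\item exact membership, separation, and linear optimization for $BL(B)$ and $P(B)$.
\end{enumerate}
Moreover, membership in $BL(B)$ and in $P(B)$ is in \textsc{RP}.
\end{theorem}

\begin{theorem}\label{thm:hard}
There is a polynomial-time many-one reduction from $\ACIT$ to non-membership in rank-$3$ Brascamp-Lieb polytopes, where the $B_j$ have integer entries of constant size. There are such instances, of size $\poly(n)$, in which exactly one subspace $W$ violates \eqref{eq:bl}, and every Gaussian rational basis of $W$ has $2^{\Omega(n)}$ bits.
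\end{theorem}

Thus membership is not \textsc{NP}-hard unless $\textsc{NP}=\textsc{RP}$. It is in \textsc{P} if and only if $\ACIT\in\textsc{P}$, and it is in \textsc{coNP} if and only if $\ACIT\in\textsc{NP}$. Either of these would imply that $\textsc{NEXP}\not\subseteq\textsc{P}/\mathrm{poly}$ or that the permanent has no arithmetic circuits of polynomial size \cite{KI04}. The question of whether the inequalities have witnessing subspaces of polynomial bit length was raised in \cite{FSG}. Theorem~\ref{thm:hard} gives a negative answer in rank three.

\subsection{Related work}
Hayashi, Hirai, and Sakabe \cite{HHS24} extracted Hall blockers from the matrix Sinkhorn iteration and asked whether the operator iteration does the same. Theorem~\ref{thm:sinkhorn} answers this question. Hirai and Sakabe \cite{HS24} described the limit of gradient descent for operator scaling, without a polynomial convergence bound. The value of the noncommutative rank can also be obtained from a single mirror descent iteration \cite{DSW26}, and in \textsc{NC} \cite{CGGRT26}. Our analysis uses comparison with sub- and supersolutions, as in nonlinear Perron-Frobenius theory \cite{LN12}. It takes from \cite{GGOW20} the idea of bounding capacity by an integer blow-up, and from \cite{FSG} the final rounding by continued fractions.

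The closest result to Theorem~\ref{thm:weighted} is that of Iwamasa, Oki, and Soma \cite{IOS25}. Using \cite{FSG} and the reduction of \cite{DM17}, they solve the weighted problem for acyclic quivers in time polynomial in $\max_i|\theta_i|$. They also decide semistability in strongly polynomial time when all arrows have rank one. Our plan of rounding the weights and then contracting comes from strongly polynomial algorithms for flows \cite{Tar85}. Our hardness proof uses von Staudt's classical encoding of arithmetic by points and lines.

\paragraph{Organization of the paper.}
Section~\ref{sec:pre} collects preliminaries, and Section~\ref{sec:high} presents both algorithms. Sections~\ref{sec:plain} and~\ref{sec:weighted} prove Theorems~\ref{thm:sinkhorn} and~\ref{thm:weighted}, independently of each other. Section~\ref{sec:bl} treats Brascamp-Lieb polytopes.

\section{Definitions and preliminaries}\label{sec:pre}

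\paragraph{Notation.}
We write $\|\cdot\|$ for the operator norm and $\preceq$ for the Loewner order. In an inner product space, $S^\perp$ is the orthogonal complement of $S$, and $X|_S$ is the compression of a Hermitian matrix $X$ to $S$. Over a general field, $S^\perp$ is the annihilator of $S$ in the dual space.

\subsection{Quiver representations and shrunk subspaces}
\begin{definition}[Instance]
An \emph{instance} $(V,\caB,\theta)$ consists of a vector space $V=\bigoplus_iV_i$, a basis of an algebra $\caB\subseteq\End V$ that contains the projections $e_i$ onto the $V_i$, and real weights $\theta_i$. We call the indices $i$ \emph{vertices}, and we always discard those with $V_i=0$. A \emph{subrepresentation} is a $\caB$-invariant subspace $U$. It satisfies $U=\bigoplus_iU_i$ with $U_i=e_iU$.
\end{definition}

A quiver representation of total dimension $n$ yields an instance: let $\caB$ be generated by the $e_i$ and the arrows. This algebra is spanned by products of at most $n^2$ generators, and a basis can be found with $\poly(n,p)$ operations.

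Since $\theta(U+U')+\theta(U\cap U')=\theta(U)+\theta(U')$, there is a unique smallest maximizer. Suppose that $\F=\C$ and the data lie in $\Q(\sqrt{-1})$. By uniqueness, the smallest maximizer is fixed by all automorphisms of $\C$ over $\Q(\sqrt{-1})$, so it is defined over $\Q(\sqrt{-1})$.

\begin{theorem}[{\cite[Theorem~1.5 and Corollary~1.7]{IQS18}}]\label{thm:iqs}
Let $\caM\subseteq\F^{k\times l}$ be a matrix space given by a basis, and let $c=\max_E(\dim E-\dim\caM E)$. A deterministic algorithm with $\poly(k,l)$ field operations finds a subspace $E$ attaining $c$, an integer $1\le d\le\poly(k,l)$, and a matrix in $\caM\otimes\F^{d\times d}$ whose kernel has dimension $dc$.
\end{theorem}

The result is stated in \cite{IQS18} for square matrices. The rectangular case follows by padding with zeros.

Fix integer weights $\omega$ and an integer $d\ge1$. Let $S$ be an index set that contains $d\omega_i$ copies of each vertex $i$ with $\omega_i>0$. Let $T$ contain $d|\omega_i|$ copies of each $i$ with $\omega_i<0$. Write $i(s)$ for the vertex of which $s$ is a copy. For a subrepresentation $U$ put
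\[
U^+=\bigoplus_{s\in S}U_{i(s)},\qquad U^-=\bigoplus_{t\in T}U_{i(t)} .
\]
A \emph{flow} is a linear map $F:V^+\to V^-$ whose $(t,s)$ block lies in $e_{i(t)}\caB e_{i(s)}$. A flow maps $U^+$ into $U^-$, so
\begin{equation}\label{eq:weak}
\dim\ker F\ge\dim U^+-\dim U^-=d\,\omega(U).
\end{equation}
The next lemma is a form of the reduction in \cite{DM17,IOS25}.

\begin{lemma}[Small weights]\label{lem:small}
With $\poly(\dim V,\|\omega\|_\infty)$ field operations one can find a maximizer of $\omega$, an integer $d\le\poly(\dim V,\|\omega\|_\infty)$, and a flow $F$ with $\dim\ker F=d\max_U\omega(U)$.

In characteristic zero, fix a spanning set of each $e_j\caB e_i$. Then there is such a flow whose blocks are combinations of these matrices with integer coefficients in $[0,\dim V^+]$.
\end{lemma}
\begin{proof}
Let $\caM$ be the space of flows for $d=1$. Then $\caM\otimes\F^{d\times d}$ is the space of flows for $d$. Every subrepresentation $U$ satisfies $\dim U^+-\dim\caM U^+\ge\omega(U)$. Conversely, given $E\subseteq V^+$, let $U$ be the subrepresentation generated by all components of vectors of $E$. Then $E\subseteq U^+$. Also $\caM E=U^-$, because the blocks of a flow can be chosen independently. So $\dim E-\dim\caM E\le\omega(U)$. The two maxima therefore agree, and Theorem~\ref{thm:iqs} gives the first claim.

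For the second claim, take a largest nonzero minor of $F$ and view it as a polynomial in the coefficients. It has degree at most $\dim V^+$, so it is nonzero at some point of the stated grid. By \eqref{eq:weak}, the rank cannot be larger at that point.
\end{proof}

\subsection{Operator scaling}
To allow for rounding errors, let $\eta=1/(20n)$, and write $X\approx X'$ if $e^{-\eta}X'\preceq X\preceq e^\eta X'$. An \emph{approximate Sinkhorn sequence} satisfies
\[
X_0=I_n,\qquad Y_t\approx\Phi(X_t)^{-1},\qquad X_{t+1}\approx\Phi^*(Y_t)^{-1}.
\]
Let $X\succ0$, and let $Z\succ0$ act on a subspace $S$. Then
\begin{equation}\label{eq:schur}
X|_S\preceq Z\iff X^{-1}\succeq Z^{-1}\oplus0_{S^\perp}.
\end{equation}
Indeed, if $J$ is the inclusion of $S$, both sides say that $\|X^{1/2}JZ^{-1/2}\|\le1$.

Let $\vol(A)$ be the product of the nonzero singular values of $A$. Its square is the sum of the squared absolute values of the minors of order $\rk A$. So $\vol(A)\ge1$ for a Gaussian integer matrix.

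Suppose that $S\subseteq\C^k$ is defined over $\Q(\sqrt{-1})$, and that the columns of $G$ are a basis of the $\Z[\sqrt{-1}]$-module of Gaussian integer points of $S$. The \emph{logarithmic height} of $S$ is $h(S)=\log\vol(G)$. Clearly $h(S\otimes\C^d)=d\,h(S)$, and it is classical that $h(S^\perp)=h(S)$ \cite{Sch67}. The formula $\pi_S=G(G^\dagger G)^{-1}G^\dagger$ shows that the integer $\det G^\dagger G=e^{2h(S)}$ is a common denominator of the entries of $\pi_S$.

\section{Algorithms and analysis}\label{sec:high}

\subsection{Warm-up: maximum-weight closed sets}
Suppose that every $V_i$ has dimension one. A subrepresentation is then a set $U$ of vertices of a digraph that no arc leaves. Scale the weights so that the largest has absolute value $N$, and round them down to integers. Treat positive weights as supplies and negative weights as demands, and compute a maximum flow.

For the rounded weights, the amount by which $U$ falls short of the optimum is a sum of three terms: the unused supply outside $U$, the unmet demand inside $U$, and the flow entering $U$. For a maximizer of the original weights, this sum is less than the number $n$ of vertices. So a vertex with unused supply at least $n$ belongs to every maximizer, and a vertex with unmet demand at least $n$ belongs to none. An arc that carries flow at least $n$ can be reversed and then contracted. If $N$ is a large enough polynomial in $n$, one of these cases occurs.

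For subspaces, vertices and arcs are replaced by infinitely many vectors and functionals, and the amount of flow is replaced by the rank of a matrix. We then have to locate the low-rank elements of a matrix space. This is a MinRank problem, but a polynomial approximation factor is enough for us. Such an approximation turns out to be a shrunk subspace problem with small weights (Lemma~\ref{lem:hull}).

\subsection{High-level description of the algorithms}

\subsubsection*{Unit weights}
The Sinkhorn iterates grow faster on $R^*$ than on its complement. We bound both rates and also the height of $R^*$.

\begin{theorem}[Growth]\label{thm:growth}
Every approximate Sinkhorn sequence satisfies
\[
X_t|_{(R^*)^\perp}\preceq e^{O(n^2\Lambda)+t/(4n)}I,\qquad X_t\succeq e^{-O(n^2\Lambda)+t/(2n)}\pi_{R^*}.
\]
\end{theorem}

\begin{theorem}[Height]\label{thm:height}
$h(R^*)=O(n^2\Lambda)$.
\end{theorem}

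A threshold between the two rates separates $R^*$ from its complement. This gives Algorithm~\ref{alg:plain}.

\begin{Algorithm}
Algorithm \textsc{PlainSinkhorn}$(A_1,\dots,A_p)$:
\begin{description}
\item[Input:] Gaussian integer matrices with $\Phi(I_n)\succ0$ and $\Phi^*(I_m)\succ0$.
\item[Output:] The projection $\pi_{R^*}$.
\item[Algorithm:] Let $D_0=e^{O(n^2\Lambda)}$ be the bound on $e^{2h(R^*)}$ from Theorem~\ref{thm:height}.
\end{description}
\begin{enumerate}
\item Run \eqref{eq:sinkhorn} for $t=C_0n^3\Lambda$ iterations, where $C_0$ is a large constant. Round each iterate to $O(t(m+n)\Lambda)$ bits.
\item Compute $\Pi=X_t(X_t+2^{\lfloor t/2n\rfloor}I_n)^{-1}$.
\item Round the real and imaginary part of each entry of $\Pi$ to the nearest fraction with denominator at most $D_0$, and \textbf{output} the result.
\end{enumerate}
\caption{The smallest shrunk subspace from the unmodified iteration.}\label{alg:plain}
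\end{Algorithm}

\subsubsection*{Arbitrary weights}
Here $n=\dim V$. The following two theorems replace the steps of the warm-up.

\begin{theorem}[Localization]\label{thm:local}
Given an instance with $\theta\ne0$, one can compute with $\poly(n)$ operations subrepresentations $V_\lo\subseteq V_\hi$ and an algebra $\caB'\supseteq\caB$ such that:
\begin{enumerate}
\item every maximizer $U$ is $\caB'$-invariant and satisfies $V_\lo\subseteq U\subseteq V_\hi$;
\item if $V_\lo=0$ and $V_\hi=V$, then some composition factor of the $\caB'$-module $V$ is nonzero at two distinct vertices.
\end{enumerate}
\end{theorem}

\begin{theorem}[Contraction]\label{thm:contract}
Suppose that some composition factor of the $\caB$-module $V$ is nonzero at two distinct vertices. With $\poly(n)$ operations one can compute an idempotent $e\in\caB$, $e\ne1$, and an instance $(eV,e\caB e,\tilde\theta)$ with the following property. The map $U\mapsto eU$ is a weight-preserving bijection between the subrepresentations of the two instances, with inverse $\tilde U\mapsto\caB\tilde U$. Each new weight is an old weight or a sum of two old weights.
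\end{theorem}

\begin{Algorithm}
Algorithm \textsc{WeightedShrunk}$(V,\caB,\theta)$:
\begin{description}
\item[Input:] An instance over a field $\F$.
\item[Output:] The smallest maximizer of $\theta$.
\item[Algorithm:] If $V=0$ or $\theta=0$, \textbf{output} $0$. Otherwise:
\end{description}
\begin{enumerate}
\item Compute $V_\lo$, $V_\hi$, and $\caB'$ by Theorem~\ref{thm:local}.
\item If $V_\lo\ne0$ or $V_\hi\ne V$, recurse on the instance induced by $\caB$ on $V_\hi/V_\lo$. \textbf{Output} the preimage of the answer in $V_\hi$.
\item Otherwise apply Theorem~\ref{thm:contract} to $(V,\caB',\theta)$ and recurse on the contracted instance. If the answer is $\tilde U$, \textbf{output} $\caB'\tilde U$.
\end{enumerate}
\caption{The smallest shrunk subspace for arbitrary weights.}\label{alg:weighted}
\end{Algorithm}

\section{Analysis of \textsc{PlainSinkhorn}}\label{sec:plain}
Put $R=R^*$ and $W=\caA R$. Since $\delta(R)\ge0$, we have $\dim W\le\dim R\le n$. As maps $R\oplus R^\perp\to W\oplus W^\perp$, the matrices have the form
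\[
A_i=\begin{bmatrix}C_i&*\\0&D_i\end{bmatrix}.
\]

\subsection{Two integer certificates}
We use that $R$ stays optimal when the weights are perturbed slightly.

\begin{lemma}\label{lem:cert}
Let $(a,b)$ be $(1,1)$ or $(n,n+1)$. There are $d\geq1$ and matrices $Z_i\in\Z^{db\times da}$ of norm $e^{O(\Lambda)}$ such that $C=\sum_iC_i\otimes Z_i$ is surjective, $D=\sum_iD_i\otimes Z_i$ is injective, and
\[
\vol(C),\ \vol(D)\ge e^{-O(dan\Lambda)}.
\]
\end{lemma}
\begin{proof}
We first check that $R$ maximizes $a\dim U-b\dim\caA U$. For $(n,n+1)$ this function is $n\delta(U)-\dim\caA U$. If $\delta(U)=\delta(R)$, then $U\supseteq R$, so $\dim\caA U\ge\dim W$. Otherwise $n\delta(U)\le n\delta(R)-n\le n\delta(R)-\dim W$. In both cases $U$ is no better than $R$.

Apply Lemma~\ref{lem:small} to the arrows $A_i:\C^n\to\C^m$ with weights $(a,-b)$. We obtain $d\le\poly(m,n)$ and $F=\sum_iA_i\otimes Z_i$, where the $Z_i$ have integer entries in $[0,dan]$, such that
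\[
\dim\ker F=da\dim R-db\dim W.
\]
Now $\ker C\subseteq\ker F$, and $\dim\ker C$ is at least this number. Hence $C$ is surjective and $\ker F=\ker C$. If $Dy=0$, then by surjectivity $F(x,y)=0$ for some $x$, which forces $y=0$. So $D$ is injective.

The bijection $(\ker F)^\perp\to\Img F$ is block triangular with respect to the orthogonal decompositions $(\Img C^\dagger)\oplus(R^\perp\otimes\C^{da})$ and $(W\otimes\C^{db})\oplus\Img D$. Therefore $\vol(C)\vol(D)=\vol(F)\ge1$. Both $C$ and $D$ have rank at most $dan$ and norm at most $\|F\|\le e^{O(\Lambda)}$. So each factor is at most $e^{O(dan\Lambda)}$, and the lower bounds follow.
\end{proof}

\subsection{The height of the smallest shrunk subspace}
\begin{proof}[Proof of Theorem~\ref{thm:height}]
For a nonzero Gaussian integer matrix $F$ and a subspace $S$ defined over $\Q(\sqrt{-1})$, we claim that
\begin{equation}\label{eq:height}
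h(FS)\le h(S)+\rk F\cdot\log\|F\|.
\end{equation}
Choose a basis $(G_0\ G_1)$ of the integer points of $S$ in which $G_0$ is a basis of the integer points of $S\cap\ker F$. Let $G_1'$ be the projection of $G_1$ orthogonal to $S\cap\ker F$. Then $e^{h(S)}=\vol(G_0)\vol(G_1')\ge\vol(G_1')$. The columns of $FG_1'=FG_1$ are integer vectors that form a basis of $FS$. Thus $e^{h(FS)}\le\vol(FG_1')\le\|F\|^{\dim FS}\vol(G_1')$. Since $\|F\|\ge1$, this proves \eqref{eq:height}.

For $F=\sum_iA_i\otimes Z_i$ from Lemma~\ref{lem:cert} we have
\[
F(R\otimes\C^{da})=W\otimes\C^{db},\qquad F^\dagger(W^\perp\otimes\C^{db})=R^\perp\otimes\C^{da}.
\]
Applying \eqref{eq:height} to both identities and dividing by $d$ gives $|a\,h(R)-b\,h(W)|=O(an\Lambda)$. We use both choices of $(a,b)$:
\[
h(R)=(n+1)\big(h(R)-h(W)\big)-\big(n\,h(R)-(n+1)h(W)\big)=O(n^2\Lambda).\qedhere
\]
\end{proof}

\begin{remark}
The height bound is tight up to a constant factor when $M\ge n$. Let $n=2k+1$, let $u_0,\dots,u_{k-1}$ be the standard basis of $\C^k$, and let $J$ be the shift $u_j\mapsto u_{j+1}$, with $Ju_{k-1}=0$. Put $v=(u_0,u_0)$, $A_1=[\,0\ \ I_{2k}\,]$, and $A_2=[\,v\ \ J\oplus MJ\,]$. Then $\delta(U)\le1$, with equality exactly when $U=\C\oplus S$ for a $(J\oplus MJ)$-invariant subspace $S\ni v$. The smallest such $S$ is spanned by the vectors $(u_j,M^ju_j)$. So $h(R^*)=\frac12\sum_{j<k}\log(1+M^{2j})=\Omega(n^2\log M)$.
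\end{remark}

\subsection{Growth of the iterates}
Define $\Psi(X)=\sum_iD_iXD_i^\dagger$ for $X$ acting on $R^\perp$, and $\Gamma(Y)=\sum_iC_i^\dagger YC_i$ for $Y$ acting on $W$. Both domains have dimension at most $n$. The next lemma supplies the matrices with which we compare the iterates.

\begin{lemma}\label{lem:barrier}
Let $(\Xi,\rho)$ be $(\Psi,1)$ or $(\Gamma,1+1/n)$, and let $\lambda=\rho-1/(10n)$. There are positive definite $P,Q$ with eigenvalues in $[e^{-O(n^2\Lambda)},e^{O(n^2\Lambda)}]$ such that
\[
\Xi(P)\preceq Q^{-1},\qquad\Xi^*(Q)\succeq\lambda P^{-1}.
\]
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:cap}
\det(I+\Xi(X))\ge e^{-O(n\Lambda)}(\det X)^\rho\qquad\text{for all }X\succ0.
\end{equation}
For $\Psi$, use Lemma~\ref{lem:cert} with $(a,b)=(1,1)$. By the Cauchy-Schwarz inequality,
\[
D(X\otimes I)D^\dagger\preceq p\sum_iD_iXD_i^\dagger\otimes Z_iZ_i^\dagger\preceq\kappa\,\Psi(X)\otimes I
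\]
for some $1\le\kappa\le e^{O(\Lambda)}$. Since $D$ is injective, the nonzero eigenvalues of the left side have product $\vol(D)^2(\det X)^d$. Hence
\[
\det(I+\Psi(X))^d\ge\det\big(I+\kappa^{-1}D(X\otimes I)D^\dagger\big)\ge\kappa^{-\rk D}\vol(D)^2(\det X)^d.
\]
For $\Gamma$, take $(a,b)=(n,n+1)$ and argue in the same way with the injective map $C^\dagger$. This gives
\[
\det(I+\Gamma(X))^{da}\ge\kappa^{-\rk C}\vol(C)^2(\det X)^{db}.
\]
In both cases the rank is at most $dan$, and \eqref{eq:cap} follows.

Let $\sigma=1/\tr\Phi(I_n)$, so that $e^{-O(\Lambda)}\le\sigma\le1$. Consider
\[
g(X)=\lambda\log\det X-\log\det(I+\Xi(X))\qquad\text{on }\{X\succeq\sigma I\}.
\]
Since $\tr\Xi(\sigma I)\le1$, we have $g(\sigma I)\ge-O(n\Lambda)$. By \eqref{eq:cap}, $g(X)\le O(n\Lambda)-\frac1{10n}\log\det X$. So $g$ attains its maximum at some $P$ with $\log\det P\le O(n^2\Lambda)$. Together with $P\succeq\sigma I$, this bounds the eigenvalues of $P$. Put $Q=(I+\Xi(P))^{-1}$, whose eigenvalues then satisfy the stated bounds as well. Every positive semidefinite direction is feasible at $P$, so the gradient $\lambda P^{-1}-\Xi^*(Q)$ is negative semidefinite.
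\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
The first bound is void if $R^\perp=0$. Otherwise take $P,Q,\lambda$ from Lemma~\ref{lem:barrier} for $\Psi$, and suppose that $X_t|_{R^\perp}\preceq cP$. Then
\[
\Phi(X_t)|_{W^\perp}=\Psi(X_t|_{R^\perp})\preceq cQ^{-1},
\]
so $Y_t\succeq e^{-\eta}c^{-1}(0\oplus Q)$ by \eqref{eq:schur}. Since $\Phi^*(0\oplus Q)=0\oplus\Psi^*(Q)$, we get
\[
X_{t+1}^{-1}\succeq e^{-2\eta}\lambda c^{-1}(0\oplus P^{-1}).
\]
By \eqref{eq:schur} again, $X_{t+1}|_{R^\perp}\preceq e^{2\eta}\lambda^{-1}cP$. The factor $e^{2\eta}\lambda^{-1}$ is at most $e^{1/(10n)+1/(9n)}\le e^{1/(4n)}$. At $t=0$ we may take $c=e^{O(n^2\Lambda)}$, and the first bound follows by induction.

The second bound is void if $R=0$. Otherwise take $P,Q,\lambda$ for $\Gamma$, so that $P$ acts on $W$ and $Q$ acts on $R$. Suppose that $X_t\succeq c(Q\oplus0)$. Then
\[
\Phi(X_t)\succeq c\,(\Gamma^*(Q)\oplus0)\succeq c\lambda\,(P^{-1}\oplus0),
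\]
so $Y_t|_W\preceq e^\eta(c\lambda)^{-1}P$. Hence $\Phi^*(Y_t)|_R=\Gamma(Y_t|_W)\preceq e^\eta(c\lambda)^{-1}Q^{-1}$, and so
\[
X_{t+1}\succeq e^{-2\eta}\lambda c\,(Q\oplus0).
\]
Here $\log\lambda=\log(1+0.9/n)\ge(\log1.9)/n>0.6/n$, so $e^{-2\eta}\lambda\ge e^{1/(2n)}$. At $t=0$ we may take $c=e^{-O(n^2\Lambda)}$.
\end{proof}

\subsection{Correctness of \textsc{PlainSinkhorn}}
\begin{proof}[Proof of Theorem~\ref{thm:sinkhorn}]
Let $Z=2^{-\lfloor t/2n\rfloor}X_t$, so that $\Pi=Z(I+Z)^{-1}$. The number $(\log2)/2=0.346\ldots$ exceeds $1/4$ by more than $1/11$, and it falls short of $1/2$ by more than $1/11$. So Theorem~\ref{thm:growth} and \eqref{eq:schur} give
\[
Z|_{R^\perp}\preceq\eps I,\qquad Z^{-1}|_R\preceq\eps I,\qquad\text{where }\eps=e^{O(n^2\Lambda)-t/(11n)}.
\]
We have $\Pi^2\preceq\Pi\preceq Z$ and $(I-\Pi)^2\preceq I-\Pi\preceq Z^{-1}$. Therefore
\[
\|\Pi-\pi_R\|=\|\Pi\pi_{R^\perp}-(I-\Pi)\pi_R\|\le2\sqrt\eps,
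\]
which is the claimed estimate. For large $C_0$ the error is less than $1/(2D_0^2)$. Distinct fractions with denominators at most $D_0$ differ by at least $1/D_0^2$, so the last step returns $\pi_R$.

The matrices $\Phi(I_n)$ and $\Phi^*(I_m)$ are positive definite with Gaussian integer entries, so their eigenvalues lie between $e^{-O((m+n)\Lambda)}$ and $e^{O(\Lambda)}$. By induction, all iterates up to time $t$ have eigenvalues between $e^{-O(t(m+n)\Lambda)}$ and $e^{O(t(m+n)\Lambda)}$. Rounding to $O(t(m+n)\Lambda)$ bits therefore yields an approximate Sinkhorn sequence. An iteration costs $O(pmn(m+n)+(m+n)^3)$ operations. The continued fraction expansions cost $O(n^4\Lambda)$ operations in total.

It remains to remove the invertibility assumption. Keep a maximal independent set of rows of $[A_1\ \cdots\ A_p]$. This does not change any $\dim\caA U$. Next choose a coordinate subspace $E$ complementary to $K=\bigcap_i\ker A_i$. Every maximizer contains $K$, so $R^*$ is the sum of $K$ and the smallest shrunk subspace of the restriction of $\caA$ to $E$. Both steps are Gaussian eliminations with $O(pmn(m+n))$ operations.
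\end{proof}

\section{Analysis of \textsc{WeightedShrunk}}\label{sec:weighted}

\subsection{Locating the low-rank elements of a matrix space}
For a linear map $\mu:X\to\Hom(Y,Z)$ and a subspace $H\subseteq X$, let $J(H)=\sum_{x\in H}\Img\mu(x)$.

\begin{lemma}[Low-rank hull]\label{lem:hull}
Given $\mu$ and an integer $K\ge1$, one can compute a subspace $H\subseteq X$ such that
\begin{enumerate}
\item $H$ contains every $x$ with $\rk\mu(x)<K$, and
\item $\dim J(H)\le K\dim X$.
\end{enumerate}
The number of field operations is polynomial in $K$ and the dimensions of $X,Y,Z$.
\end{lemma}
\begin{proof}
Let $H$ maximize $K\dim H-\dim J(H)$. If $x\notin H$ and $\rk\mu(x)<K$, then adding $x$ to $H$ would increase this value. The value is nonnegative, by comparison with $H=0$, and this gives the second property. To find $H$, apply Lemma~\ref{lem:small} with weights $(K,-1)$ to the arrows $X\to Z$ given by $x\mapsto\mu(x)y$, where $y$ runs over a basis of $Y$.
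\end{proof}

\subsection{The defect of a subrepresentation}
Let $\omega$ be integer weights, and let $F:V^+\to V^-$ be a flow with $\dim\ker F=d\max_U\omega(U)$. Let $G:V^-\to V^+$ be any linear map with $FGF=F$. In the warm-up, $G$ corresponds to the reversed arcs. For a subrepresentation $U$ define the \emph{defect}
\[
\Delta(U)=\dim\ker F-d\,\omega(U)\ge0,
\]
and the three quantities
\[
\alpha(U)=\dim\frac{\ker F+U^+}{U^+},\qquad
\beta(U)=\dim\frac{U^-}{U^-\cap\Img F},\qquad
\gamma(U)=\dim\frac{GU^-+U^+}{U^+}.
\]

\begin{lemma}\label{lem:defect}
$\max\{\alpha(U),\beta(U),\gamma(U)\}\le\Delta(U)\le\alpha(U)+\beta(U)+\gamma(U)$.
\end{lemma}
\begin{proof}
Let $E=U^-\cap\Img F$. The preimage $F^{-1}(U^-)$ equals $\ker F+GE$, contains $U^+$, and has dimension $\dim\ker F+\dim E$. Since $d\,\omega(U)=\dim U^+-\dim U^-$, we get
\[
\Delta(U)=\dim\frac{\ker F+GE}{U^+}+\beta(U).
\]
The first term is at least $\alpha(U)$ and at most $\alpha(U)+\gamma(U)$. It is also at least $\gamma(U)-\beta(U)$, because $E$ has codimension $\beta(U)$ in $U^-$.
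\end{proof}

\subsection{Localization}
\begin{proof}[Proof of Theorem~\ref{thm:local}]
\emph{Rounding.} Let $N=4n^4$ and $\omega_i=\lfloor N\theta_i/\|\theta\|_\infty\rfloor$. These integers can be found by comparing $N\theta_i$ with integer multiples of $\|\theta\|_\infty$. Some vertex $i_0$ has $|\omega_{i_0}|=N$. Compute $d$ and $F$ by Lemma~\ref{lem:small}, compute $G$ by Gaussian elimination, and put $K=dn$.

If $U$ maximizes $\theta$, then every subrepresentation $U'$ satisfies
\[
\omega(U')\le\frac{N\theta(U')}{\|\theta\|_\infty}\le\frac{N\theta(U)}{\|\theta\|_\infty}<\omega(U)+n.
\]
Hence
\begin{equation}\label{eq:near}
\Delta(U)<K\qquad\text{for every maximizer $U$ of $\theta$.}
\end{equation}

\emph{Three matrix spaces.} For $\phi\in V^*$, define $\hat\phi:V^+\to\F^S$ by $\hat\phi(x)=(\phi(x_s))_{s\in S}$. For $u\in V$ and $t\in T$, let $u^{(t)}\in V^-$ have component $e_{i(t)}u$ in position $t$ and zeros elsewhere. For a subrepresentation $U$, the vectors $u^{(t)}$ with $u\in U$ and $t\in T$ span $U^-$, and
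\begin{equation}\label{eq:kernels}
U^+=\bigcap_{\phi\in U^\perp}\ker\hat\phi .
\end{equation}
Regard each block $G_{st}:V_{i(t)}\to V_{i(s)}$ as an element of $\End V$. Define three linear families of matrices:
\begin{itemize}
\item For $\phi\in V^*$, let $\mu_1(\phi):\F^S\to(\ker F)^*$ be the transpose of the restriction of $\hat\phi$ to $\ker F$.
\item For $u\in V$, let $\mu_2(u):\F^T\to V^-/\Img F$ send the $t$th basis vector to the class of $u^{(t)}$.
\item For $\xi\in(\End V)^*$, let $\mu_3(\xi):\F^T\to\F^S$ be the matrix $(\xi(G_{st}))_{s,t}$.
\end{itemize}
Write $\phi\otimes u$ for the functional $B\mapsto\phi(Bu)$ on $\End V$. The $t$th column of $\mu_3(\phi\otimes u)$ is $\hat\phi(Gu^{(t)})$. Let $U$ be a subrepresentation, $u\in U$, and $\phi\in U^\perp$. Since $u^{(t)}\in U^-$ and $\hat\phi$ vanishes on $U^+$,
\begin{equation}\label{eq:ranks}
\rk\mu_1(\phi)\le\alpha(U),\qquad\rk\mu_2(u)\le\beta(U),\qquad\rk\mu_3(\phi\otimes u)\le\gamma(U).
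\end{equation}

Apply Lemma~\ref{lem:hull} with threshold $K$ to $\mu_1,\mu_2,\mu_3$. We obtain subspaces $H_1\subseteq V^*$, $H_2\subseteq V$, and $H_3\subseteq(\End V)^*$. Set
\[
V_\lo=\caB H_1^\perp,\qquad V_\hi=\{v\in V:\caB v\subseteq H_2\},
\]
and let $\caB'$ be the algebra generated by $\caB$ and $H_3^\perp\subseteq\End V$. The number $K$ and all dimensions involved are polynomial in $n$, so this takes $\poly(n)$ operations.

\emph{Proof of the first property.} Let $U$ maximize $\theta$. By \eqref{eq:near} and Lemma~\ref{lem:defect}, all three ranks in \eqref{eq:ranks} are less than $K$. So $U^\perp\subseteq H_1$ and $U\subseteq H_2$. As $U$ is $\caB$-invariant, this gives $V_\lo\subseteq U\subseteq V_\hi$. Moreover, $\phi\otimes u\in H_3$ for all $u\in U$ and $\phi\in U^\perp$. This says that $\phi(Bu)=0$ for every $B\in H_3^\perp$, so $U$ is $\caB'$-invariant.

\emph{Proof of the second property.} Suppose that $V_\lo=0$ and $V_\hi=V$. Then $H_1=V^*$ and $H_2=V$. The images of all $\mu_1(\phi)$ span $(\ker F)^*$, and the images of all $\mu_2(u)$ span $V^-/\Img F$. By Lemma~\ref{lem:hull}, both spaces have dimension at most $Kn$. Hence $\alpha(U),\beta(U)\le Kn$ for every subrepresentation $U$.

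Now let $U$ be $\caB'$-invariant. For $u\in U$ and $\phi\in U^\perp$, the functional $\phi\otimes u$ vanishes on $H_3^\perp$, so it lies in $H_3$. Thus $\hat\phi(Gu^{(t)})\in J(H_3)$ for every $t$. It follows that $\hat\phi(GU^-)\subseteq J(H_3)$, and this space has dimension at most $Kn^2$. Letting $\phi$ run over a basis of $U^\perp$ and using \eqref{eq:kernels}, we obtain $\gamma(U)\le Kn^3$. By Lemma~\ref{lem:defect},
\[
0\le\Delta(U)\le2Kn+Kn^3\le3dn^4.
\]
Therefore any two $\caB'$-invariant subspaces $U,U'$ satisfy $|\omega(U')-\omega(U)|\le3n^4<N$.

Take a composition factor $U'/U$ of the $\caB'$-module $V$ that is nonzero at $i_0$. If it were zero at all other vertices, then $|\omega(U')-\omega(U)|=N\dim(U'/U)\ge N$, a contradiction.
\end{proof}

\subsection{Contraction}
We use Wedderburn's theorem that a finite-dimensional algebra over any field is nilpotent if it is spanned by nilpotent elements \cite[Theorem~2.3.1]{Her68}.

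\begin{proof}[Proof of Theorem~\ref{thm:contract}]
Let $E$ be a composition factor with $e_iE\ne0$ and $e_jE\ne0$, where $i\neq j$. Let $\caI$ be the span of the products $ba$, where $a$ runs over a basis of $e_j\caB e_i$ and $b$ runs over a basis of $e_i\caB e_j$. This span is closed under multiplication. Since $E$ is simple, $\caB e_iE=\caB e_jE=E$, and so $\caI e_iE=e_iE\ne0$. Thus $\caI$ is not nilpotent. By Wedderburn's theorem, one of the products $ba$ is not nilpotent. We find such $i,j,a,b$ by trying all pairs of distinct vertices and all pairs of basis elements.

Consider the Fitting decompositions $V_i=V_i'\oplus V_i''$ for $ba$ and $V_j=V_j'\oplus V_j''$ for $ab$. Explicitly, $V_i'=(ba)^nV_i\ne0$ and $V_i''=V_i\cap\ker(ba)^n$, and likewise for $j$. The projections $e_i',e_j'$ of $V$ onto $V_i',V_j'$ are polynomials in $ba$ and $ab$, so they lie in $\caB$. The map $a$ embeds $V_i'$ in $V_j'$, and $b$ embeds $V_j'$ in $V_i'$. Hence every subrepresentation $U$ satisfies
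\begin{equation}\label{eq:same}
\dim e_j'U=\dim e_i'U,\qquad e_j'U=a\,e_i'U.
\end{equation}

Let $e=1-e_j'$. It is not $1$, because $\dim V_j'=\dim V_i'>0$. The space $eV$ is the direct sum of $V_i'$, $V_i''$, $V_j''$, and the spaces at the remaining vertices. The projections onto these summands lie in $e\caB e$. Give the first three summands the weights $\theta_i+\theta_j$, $\theta_i$, and $\theta_j$, and keep the other weights.

If $U$ is $\caB$-invariant, then $eU$ is $e\caB e$-invariant, and \eqref{eq:same} gives $\tilde\theta(eU)=\theta(U)$. It also gives $U=eU+a\,e_i'U\subseteq\caB eU\subseteq U$. Conversely, if $\tilde U\subseteq eV$ is $e\caB e$-invariant, then $e\caB\tilde U=e\caB e\tilde U=\tilde U$. So the two maps are inverse to each other.
\end{proof}

\subsection{Correctness of \textsc{WeightedShrunk}}
\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
In Step~2, the subrepresentations of $V_\hi/V_\lo$ correspond to those between $V_\lo$ and $V_\hi$, with the value shifted by the constant $\theta(V_\lo)$. These include all maximizers. In Step~3, replacing $\caB$ by $\caB'$ only removes subrepresentations, and it keeps all maximizers. Theorem~\ref{thm:contract} applies by the second property in Theorem~\ref{thm:local}. In either step we get an inclusion-preserving bijection between the maximizers of the old and new instances. So the output is the smallest maximizer.

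Each call makes at most one recursive call, on a space of smaller dimension. Hence there are at most $n$ rounds, each with $\poly(n)$ operations. For rational weights, clear denominators first. The largest absolute value of a weight at most doubles in each round, so the weights keep polynomial bit length. This proves the claim for finite fields.
\end{proof}

\section{Application to Brascamp-Lieb polytopes}\label{sec:bl}

\subsection{Membership, separation, and optimization}
\begin{proof}[Proof of Theorem~\ref{thm:bl}]
Run Algorithm~\ref{alg:weighted} over $\Q(\sqrt{-1})$. Store each field element as $(y_1+y_2\sqrt{-1})/y_3$, where the integers $y_1,y_2,y_3$ are gates of one growing division-free circuit. A field operation adds $O(1)$ gates, and a zero test takes two $\ACIT$ queries. The output is a basis given by circuits, together with its dimension vector. This proves the first item.

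For $BL(B)$, first test $x\ge0$ and the equation in \eqref{eq:bl}. Then consider the arrows $B_j:\C^n\to\C^{n_j}$, with weight $1$ on $\C^n$ and weight $-x_j$ on $\C^{n_j}$. A subrepresentation is a tuple $(W,U_1,\dots,U_p)$ with $U_j\supseteq B_jW$. So $x\in BL(B)$ if and only if the maximum is $0$. Otherwise, the dimension vector of a maximizer gives a valid inequality $\sum_jx_j\dim U_j\ge\dim W$ that $x$ violates. For $P(B)$, use the inclusions $\row B_j\to\C^n$, with weights $x_j$ and $-1$.

Both polytopes are defined by inequalities with integer coefficients of absolute value at most $n$. So the separation algorithm yields exact linear optimization in oracle-polynomial time \cite[Theorem~6.4.9]{GLS88}.

For the last claim, we show that deciding whether the maximum is $0$ is in \textsc{RP}. View each space over $\Q(\sqrt{-1})$ as a space over $\Q$, and add a loop for multiplication by $\sqrt{-1}$. This doubles all dimensions and keeps the same subrepresentations. After clearing denominators, the arrows and the weights are integral. Let $\opt$ be the maximum over $\Q$, and let $\opt_q$ be the maximum after reduction modulo a prime $q$.

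A rational subrepresentation meets each integer lattice in a direct summand, so it reduces to a subrepresentation with the same dimension vector. Hence $\opt_q\ge\opt$ for every $q$.

For the converse, use the existence statement of Lemma~\ref{lem:small} with $\omega=\theta$, taking products of at most $n^2$ generators as spanning sets. It gives an integer flow $F$ with $\dim\ker F=d\cdot\opt$. The size of $F$ and its entries are at most $2^{\poly}$, where $\poly$ denotes a polynomial in the input length. A largest nonzero minor of $F$ therefore has at most $2^{\poly}$ prime divisors. For every other prime $q$, the reduction of $F$ is a flow with the same nullity, and \eqref{eq:weak} gives $\opt_q\le\opt$.

So we choose a random prime $q$ with a large enough polynomial number of bits, compute $\opt_q$ by Theorem~\ref{thm:weighted}, and accept if $\opt_q=0$. A non-member is never accepted, and a member is accepted with probability at least $1/2$.
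\end{proof}

\subsection{Hardness in rank three}
The problem $\ACIT$ is many-one equivalent to its special case without variables \cite{ABKM09}. So we are given a straight-line program that starts from the constant $-1$ and uses $+$ and $\times$, and we must decide whether its output $z$ is zero. We simulate the program by joins and meets in the projective plane, and we use rapidly decreasing weights to force the steps in order.

\begin{lemma}\label{lem:gadget}
From the program one can construct, in polynomial time, a quiver representation without loops and rational weights $\theta$ such that:
\begin{enumerate}
\item every $V_i$ is $\C^3$, and the arrows have integer entries of constant size;
\item $\theta(V)=0$ and $\sum_i|\theta_i|<2/3$;
\item if $z\ne0$, then no subrepresentation has $\theta(U)>0$, and if $z=0$, then exactly one does.
\end{enumerate}
The number of vertices is linear in the length of the program. If $z=0$, then for every value $a$ computed by the program, the subrepresentation in item~3 has a component equal to $\langle(1,0,0),(0,a,1)\rangle$.
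\end{lemma}
\begin{proof}
\emph{The geometric program.} Call subspaces of $\C^3$ of dimension one and two \emph{points} and \emph{lines}. Use affine coordinates $(\mathsf x,\mathsf y)$ for the point $\langle(\mathsf x,\mathsf y,1)\rangle$. Encode a number $a$ by the line $\ell_a=\{\mathsf y=a\}$. We use nine \emph{constants}: the origin $O$; the points $\infty_h,\infty_v,\infty_d$ at infinity in the directions $(1,0),(0,1),(1,1)$; and the lines $\ell_{-1}$, $\ell_0$, $\{\mathsf x=0\}$, $\{\mathsf x=1\}$, $\{\mathsf x=\mathsf y\}$. Writing $\vee$ for the join, we have
\begin{align*}
\{\mathsf x=b\}&=(\ell_b\cap\{\mathsf x=\mathsf y\})\vee\infty_v,\\
\{\mathsf y=\mathsf x+a\}&=(\ell_a\cap\{\mathsf x=0\})\vee\infty_d,&
\ell_{a+b}&=(\{\mathsf x=b\}\cap\{\mathsf y=\mathsf x+a\})\vee\infty_h,\\
\{\mathsf y=a\mathsf x\}&=(\ell_a\cap\{\mathsf x=1\})\vee O,&
\ell_{ab}&=(\{\mathsf x=b\}\cap\{\mathsf y=a\mathsf x\})\vee\infty_h.
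\end{align*}
For all $a$ and $b$, each of these steps joins two distinct points or meets two distinct lines. We thus obtain a sequence of steps $1,\dots,k-1$ that computes $\ell_z$. Let step $k$ be the meet of $\ell_z$ and $\ell_0$. Its result is a point if $z\neq0$ and a line if $z=0$.

\emph{The representation.} Create a vertex for each constant and each step. Let $E_i$ be the point or line that belongs to vertex $i$. For each ordered pair of distinct constants $c,c'$, add arrows $c\to c'$ that form an integer basis of the space of maps sending $E_c$ into $E_{c'}$. For a join step, add identity arrows from its two operands to it. For a meet step, add identity arrows from it to its two operands. For a step $j$ define
\[
g_j(U)=\begin{cases}\dim U_{\ell_0}-\dim U_j&\text{if $j$ is a join,}\\ \dim U_j-\dim U_O&\text{if $j$ is a meet,}\end{cases}
\]
and let $\theta(U)=\sum_{j=1}^k4^{-j}g_j(U)$. Items~1 and~2 are immediate. Since $g_j(U)$ is an integer in $[-3,3]$, the sign of $\theta(U)$ is the sign of the first nonzero $g_j(U)$.

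\emph{The subrepresentations.} Say that $U$ is \emph{empty}, \emph{exact}, or \emph{full} on a set of vertices if $U_i=0$, $U_i=E_i$, or $U_i=\C^3$, respectively, for all $i$ in the set. Every subrepresentation is in one of these three states on the constants. Indeed, if $U_c\not\subseteq E_c$ for some $c$, then $U_{c'}=\C^3$ for all other constants $c'$, and hence for $c$ as well. Otherwise, if some $U_c\ne0$, then $U_{c'}=E_{c'}$ for all other constants $c'$, and hence for $c$ as well.

Suppose that $U$ is in one state on the constants and all steps before $j$. If $j$ is a join, then $U_j$ contains the sum of its operands. This sum has dimension $0$, $2$, or $3$ according to the state, which is $\dim U_{\ell_0}$. If $j$ is a meet, then $U_j$ lies in the intersection of its operands. This intersection has dimension $0$, $1$, or $3$, which is $\dim U_O$. The only exception is when $j=k$, the state is exact, and $z=0$. Outside this exception, $g_j(U)\le0$, with equality only if the state continues to step $j$.

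By induction, $\theta(U)>0$ requires that $z=0$, that $U$ is exact before step $k$, and that $U_k=\ell_0$. Conversely, if $z=0$, then the spaces $E_i$ form a subrepresentation of value $4^{-k}>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take the representation from Lemma~\ref{lem:gadget}, and identify $V=\bigoplus_iV_i$ with $\C^n$. Let $r$ be the number of arrows, let $r_i$ be the number of arrows leaving $i$, and let $\eps=1/(4r)$. We use the following three-dimensional subspaces $L\subseteq\C^n$, with coefficients $x_L>0$:
\begin{itemize}
\item each $V_i$, with coefficient $1-\eps r_i+\eps^2\theta_i$;
\item for each arrow $A:V_i\to V_j$, its graph $L_A=\{v+Av:v\in V_i\}$, with coefficient $\eps$.
\end{itemize}
For an arbitrary subspace $U\subseteq\C^n$, let $f(U)=\sum_Lx_L\dim(U\cap L)-\dim U$. Then
\begin{align*}
f(U)={}&\Big[\sum_i\dim(U\cap V_i)-\dim U\Big]+\eps\sum_{A:V_i\to V_j}\big[\dim(U\cap L_A)-\dim(U\cap V_i)\big]\\
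&+\eps^2\sum_i\theta_i\dim(U\cap V_i).
\end{align*}
The second term is at most $3r\eps=3/4$, and the third has absolute value less than $2\eps^2\le1/8$. If $U\ne\bigoplus_i(U\cap V_i)$, then the first term is at most $-1$, so $f(U)<0$.

Suppose instead that $U=\bigoplus_iU_i$ with $U_i\subseteq V_i$. The first term vanishes. Since there are no loops, $\dim(U\cap L_A)=\dim\{v\in U_i:Av\in U_j\}$. So each bracket in the second term is a nonpositive integer, and it is zero exactly when $AU_i\subseteq U_j$. If $U$ is not a subrepresentation, then $f(U)<-\eps+2\eps^2<0$. If it is one, then $f(U)=\eps^2\theta(U)$. In particular $f(\C^n)=0$, that is, $3\sum_Lx_L=n$.

Let $B_L$ be a $3\times n$ integer matrix, with entries of constant size, whose rows span $L$. For a subspace $U$, let $W=\{w:u^Tw=0\text{ for all }u\in U\}$. Then $\dim W=n-\dim U$ and $\dim B_LW=3-\dim(U\cap L)$. Hence
\[
\dim W-\sum_Lx_L\dim B_LW=f(U).
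\]
By Lemma~\ref{lem:gadget}, $x\notin BL(B)$ if and only if $z=0$, and in that case exactly one subspace $W$ violates \eqref{eq:bl}.

Finally, consider a program of length $O(s)$ that computes $a=2^{2^s}$ by repeated squaring and then outputs $a+(-1)a$. Here $n=O(s)$. From any Gaussian rational basis of the violating subspace $W$, Gaussian elimination recovers $U$, the line $\ell_a$, and the number $a$ in polynomial time. Since $a$ has more than $2^s$ bits, the basis has $2^{\Omega(n)}$ bits.
\end{proof}

\end{document}
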